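\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Double dimers on a triangular lattice]
{The classical dimer model on a triangular lattice: Critical percolation of the transition graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the transition graph of two independent uniform dimer coverings of the triangular lattice. Local correlations in this model decay exponentially. We prove that the transition graph is nevertheless critical in the sense of planar percolation. The regions that it separates have the box-crossing property, loops occur on all scales, there is no infinite path, and the probability that the loop through a given site has diameter at least $n$ lies between $c/n$ and $Cn^{-a}$. The proof rests on a gluing inequality which replaces the FKG inequality and assumes no positive association. The same inequality gives the Russo--Seymour--Welsh theorem for every symmetric, strongly mixing, finite-range Ising-type field on the triangular lattice, whatever the signs of its interactions.
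\end{abstract}

\maketitle

\section{Introduction}

We return to the model studied by Fendley, Moessner, and Sondhi \cite{FMS}, Basor and Ehrhardt \cite{BE}, and Basor and Bleher \cite{BB}, that of close-packed dimers on the triangular lattice. We take the isotropic weights
\begin{equation}
w_h=w_v=w_d=1,
\end{equation}
for which the superposition of all coverings is the resonating valence bond (RVB) state of the quantum dimer model \cite{RK,MS}. The works just cited describe a massive model. The monomer-monomer correlation function has a positive limit, and the correlation length found in \cite{BB} is about $0.6$ lattice spacings.

The basic geometric object of RVB theory is the {\it transition graph} $M_1\triangle M_2$ of two coverings, also called the double-dimer configuration. Its loops determine the overlap of two valence bond states. If $M_1$ has two monomers, then an open path joins them, and the monomer-monomer correlation function is the relative weight of such configurations. On the square lattice the loops are conformally invariant, see \cite{Ken2,Dub,OAI}. On the triangular lattice they are expected to behave as the hulls of critical percolation, in spite of the short correlation length. Related dimer-loop models are studied in \cite{PKD}. We know of no earlier proof even of the absence of an infinite path.

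Our goal is to prove that the transition graph is critical. Color the faces by $+$ and $-$ so that the color changes exactly across $M_1\triangle M_2$. We show in Theorems \ref{main} and \ref{loops} that for every rectangle $\RR$ and all large $n$,
\begin{gather}
c\le \PP\big(n\RR\text{ is crossed lengthwise in color }+\big)\le 1-c,\label{i1}\\
\PP\big(\text{a loop in }\{n\le|z|\le 2n\}\text{ surrounds }0\big)\ge c,\label{i2}\\
c\,n^{-1}\le \PP\big(0\text{ lies on a loop or path of diameter}\ge n\big)\le Cn^{-a},\label{i3}
\end{gather}
with positive constants, $c$ in \eqref{i1} depending on $\RR$. We do not prove conformal invariance, we do not identify the exponent in \eqref{i3}, and we do not treat anisotropic weights.

The Pfaffian formulae give no direct access to these probabilities. The usual route to \eqref{i1} is Russo--Seymour--Welsh (RSW) theory \cite{Rus,SW}. Its general forms, due to Tassion \cite{Tas} and K\"ohler-Schindler and Tassion \cite{KST}, assume the FKG inequality, which is not available here. Without FKG, the closest results that we know are the perturbative RSW theorem of Beffara and Gayet \cite{BG}, the off-critical results of Muirhead, Rivera, and Vanneuville \cite{MRV}, and the constructions of long loops by the XOR trick \cite{CGHP,GR}. Finite energy alone is not enough, as the examples of H\"aggstr\"om and Mester \cite{HM} show. Our method removes the FKG assumption for strongly mixing fields in general, see Theorem \ref{spins}.

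The proof has the following steps.
\begin{enumerate}
\item We show that a large hexagon can always be filled with dimers so as to join all $+$ faces along its boundary.
\item We invert the Kasteleyn matrix in a half-plane with an arbitrary boundary condition, and deduce a mixing estimate.
\item We show that any given event is almost independent of the configuration on a sparse grid in a random position.
\item Given the grid, its cells are independent. An entropy argument in this product space gives the gluing inequality.
\item We run Tassion's renormalization with the gluing inequality in place of FKG.
\end{enumerate}

Several ideas here come from elsewhere. Step 2 uses the positive commutator method for edge states, as in \cite{FGW}. Step 3 uses a martingale decomposition in the manner of Lu and Yau \cite{LY}, and the comparison of quenched and annealed crossing probabilities recalls \cite{AGMT}. Step 4 uses Marton's sequential coupling \cite{Mar}, and the inequality obtained is a relative of reverse hypercontractivity \cite{MOS}. Step 5 adapts \cite{Tas} to hexagonal symmetry. Xu \cite{Xu} has recently established a spectral gap for the quantum model, so we claim no novelty for mixing as such. We need a particular one-sided form of it, which we prove directly.

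Sections \ref{color}--\ref{cross} carry out the five steps in order, and Section \ref{spinsec} deals with spin systems. The proofs which are specific to dimers are placed in Appendices \ref{AppA}--\ref{AppC}. Throughout, $C$ and $\ka$ denote large and small positive constants which may change from line to line.

\section{Transition graph as a coloring of faces}\label{color}

The lattice has vertices $p=(p_1,p_2)=(x,y)\in\Z^2$ and edges in the directions $(1,0)$, $(0,1)$, $(-1,1)$. Distances refer to the embedding $(x,y)\mapsto x+ye^{i\pi/3}$. For a finite vertex set $\La$, let $Z(\La)$ be its number of perfect matchings. Define an antisymmetric matrix $K$, supported on edges, by
\begin{equation}\label{K}
\begin{gathered}
K\big((x,y),(x,y+1)\big)=1,\\
K\big((x,y),(x+1,y)\big)=K\big((x+1,y),(x,y+1)\big)=(-1)^y.
\end{gathered}
\end{equation}
The product of its entries counterclockwise around each face is $-1$, so $K$ is a Kasteleyn matrix. We use the following classical facts \cite{Kas,Ken1}. Suppose that the complement of $\La$ is connected and $Z(\La)>0$. Then $|\Pf K_\La|=Z(\La)$. Put $G_\La=K_\La^{-1}$. In the uniform matching of $\La$, the probability of a set of disjoint dimers is the modulus of the Pfaffian of $G_\La$ restricted to their endpoints. Moreover,
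\begin{equation}\label{ratio}
|G_\La(p,q)|\le \frac{Z(\La-p-q)}{Z(\La)},
\end{equation}
with equality if the complement of $\La-p-q$ is connected.

By Theorem \ref{mix} below, the model has exactly one Gibbs measure. Let $M_1,M_2$ be independent samples from it. Each vertex meets $0$ or $2$ edges of $M_1\triangle M_2$. Hence there are two colorings of the faces which change sign exactly across these edges, and we choose one by a fair coin. The resulting law $\PP$ is invariant under lattice automorphisms and under the exchange of colors.

The {\it plus set} is the union of the closed $+$ faces, and a {\it plus curve} is a curve in it. The $+$ faces at a vertex are consecutive. Therefore a plus curve can be moved, by an arbitrarily small amount, into the interior of the plus set, where it meets no loop. The same holds for the other color.

For $b-a\ge m$ define the hexagon
\begin{equation}
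H_m[a,b]=\{0\le y\le 2m,\ \ a-m\le x\le b,\ \ a\le x+y\le b+m\}.
\end{equation}
It is regular when $b-a=m$.

\begin{theo}\label{hex}
The following holds for all sufficiently large $m$.

{\rm (a)} Let $H$ be $H_m[a,b]$ or $H_m[a,b]\cap\{y\ge1\}$. If $S$ is any set of boundary vertices of $H$ with $|H\setminus S|$ even, then $H\setminus S$ has a perfect matching.

{\rm (b)} Let $H$ be regular. In any colored configuration, fix the dimers with an endpoint outside $H$ and the colors outside $H$. The remaining dimers can be chosen so that one $+$ face of $H$ is joined to every exterior $+$ face sharing an edge with $H$, by plus curves which use only faces having a vertex in $H$.
\end{theo}

The proof is in Appendix \ref{AppA}. For each boundary condition we fix one choice as in (b), and call it the {\it top filling}.

\section{Loss of boundary conditions}\label{loss}

The matrix $K$ is invertible on $\ell^2(\Z^2)$, and $|K^{-1}(p,q)|\le Ce^{-\ka|p-q|}$. In a half-plane there is in addition exactly one mode which travels along the boundary, and removing boundary vertices creates no others.

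\begin{theo}\label{half}
Let $\mathbb H$ be $\{y\ge j\}$ or $\{y\le j\}$, and let $S$ be a finite subset of the row $y=j$. Restrict $K$ to $\mathbb H\setminus S$. There are a matrix $R$, a vector $\be$ and a sign $\varsigma$ such that
\begin{gather}
KR=RK=I,\qquad K\be=0,\qquad |\be(p)|\le Ce^{-\ka|p_2-j|},\\
\big|R(p,q)-\varsigma\,\be(p)\be(q)\mathbf 1_{\{q_1>p_1\}}\big|\le Ce^{-\ka|p-q|}.\label{Rb}
\end{gather}
The constants do not depend on $S$.
\end{theo}

This theorem and the bound on $K^{-1}$ are proved in Appendix \ref{AppB}.

Let $a\le-10m$, $b\ge 10m$ and $b-a\le m^5$. A {\it flat strip} is obtained from $H_m[a,b]$, or from $H_m[a,b]\cap\{y\ge1\}$, by deleting any set of boundary vertices. A {\it stepped strip} is obtained from $H_m[a,b]$ by deleting all $(x,0)$ with $x<0$, any set of vertices $(x,1)$ with $x<0$, and any set of boundary vertices. In both cases we require $Z(\La)>0$.

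\begin{theo}\label{mix}
Let $m$ be large and $L=m^4$, and consider strips obtained from $H_m[-L,L]$.

{\rm (a)} Let $\La$ be $H_m[-L,L]$ with any set of boundary vertices deleted, and $Z(\La)>0$. Then $|G_\La(p,q)-K^{-1}(p,q)|\le Ce^{-\ka m}$ for $p,q\in[-m,m]\times[m/2,3m/2]$.

{\rm (b)} Let $\La,\La'$ be stepped strips which contain the origin and agree in rows $0$ and $1$ for $|x|\le L/2$. Let $z\in\La$ be a neighbor of the origin. The probabilities that the origin is matched with $z$, in $\La$ and in $\La'$, differ by at most $Ce^{-\ka m}$. Both exceed an absolute constant $\ep_0>0$.
\end{theo}

The proof is in Appendix \ref{AppC}. By (a) and the Pfaffian formula, the law in a fixed window converges as $m\to\infty$, uniformly in the boundary condition. This gives the uniqueness of the Gibbs measure used above.

\section{Conditioning on a sparse grid}\label{grid}

For a vertex $u$ let $X_u$ be the pair of its partners in $M_1,M_2$. Let $Y_u$ consist of $X_u$ and the colors of the faces at $u$. A function is {\it local}, with support $U$, if $U$ is finite and the function depends only on $Y_U=(Y_u)_{u\in U}$. Tile the plane by regular lattice hexagons of side $\ell$. The vertices on the boundaries of the tiles form the {\it grid}.

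\begin{theo}\label{sparse}
There is a function $\delta(r)$, decaying faster than any power, such that the following holds for local functions $f,g$.

{\rm (a)} If their supports are at graph distance more than $2r$, then
\[
|\Cov(f,g)|\le\delta(r)\sqrt{\Var f\,\Var g}.
\]

{\rm (b)} For each lattice translate of the grid choose a finite subset $U$ of it. The average of $\Var \E[f\,|\,Y_U]$ over the translates is at most $C\ell^{-1/2}\Var f$.
\end{theo}

\begin{proof}
Let $W$ be large and odd. We use the helical cylinder with vertices $0,\dots,2W^2-1$ and edges between numbers which differ by $1$, $W$ or $W-1$. It is locally the triangular lattice, through $(x,y)\mapsto x+Wy$. Take two independent uniform matchings. Give the lower boundary face a uniform sign $\sigma_0$, and color the other faces as before. Place the supports near row $W/2$. By Theorem \ref{mix}(a), the law in any fixed window there tends to $\PP$. It is thus enough to prove the bounds on the cylinder, up to errors $o(1)$ as $W\to\infty$.

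Let $\F_t$ be generated by $\sigma_0,X_0,\dots,X_t$, and put
\[
\Delta_tg=\E[g|\F_t]-\E[g|\F_{t-1}].
\]
The variable $Y_t$ is $\F_t$-measurable, so only $t\le W^2$ will matter.

{\it One step.} Let $\F_{t,R}$ be generated by $\F_{t-1}$ and the $Y_u$ outside the graph ball $B(t,R)$, where $R\le W/10$. The colors outside the ball are determined by $\sigma_0$ and the dimers outside it. Condition further on all dimers having an endpoint outside $t+H_m[-m^4,m^4]$, with $m=\lfloor (R/2)^{1/4}\rfloor$. In each matching the remaining vertices form a stepped strip. Theorem \ref{mix}(b) gives, with $\theta(R)=C\exp(-\ka R^{1/4})$,
\begin{equation}\label{M}
\big|\PP(X_t=z|\F_{t,R})-\PP(X_t=z|\F_{t-1})\big|\le\theta(R).
\end{equation}
It also shows that $\PP(X_t=z|\F_{t-1})$ is either $0$ or at least $\ep_0^2$. By Bayes' formula,
\begin{equation}\label{far}
|\Delta_tw|\le C\theta(R)\|w\|_\infty\quad\text{if $w$ is $\F_{t,R}$-measurable.}
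\end{equation}

{\it The sign $\sigma_0$.} Consider the matchings $\{01,23,\dots,(W-1)W\}$ and $\{0W,12,\dots,(W-2)(W-1)\}$ of $\{0,\dots,W\}$. They differ by a cycle which winds around the cylinder. Let $M_2$ use the first. Changing $M_1$ from the first to the second has the same effect on a local function $g$ as changing $\sigma_0$. By \eqref{far}, conditioning on either of these histories changes $\E[g|\sigma_0]$ by at most $CW\theta(W/10)\|g\|_\infty$. Hence $\E[g|\sigma_0]=\E g+o(1)$, and for bounded local functions
\begin{equation}\label{cov}
\Cov(f,g)=\sum_t\E[\Delta_tf\,\Delta_tg]+o(1).
\end{equation}

{\it Increments far from the support.} Let $g$ have support $U$, and let $d(t,U)>r$. Denote by $v=v_z$ the difference inside the modulus in \eqref{M}, with $R=r$. Then $|v|\le\theta(r)$ and $\E[v|\F_{t-1}]=0$. Since $g$ is $\F_{t,r}$-measurable,
\[
|\Delta_tg|\le C\max_z\big|\E[gv_z|\F_{t-1}]\big|,\qquad
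\E[gv|\F_{t-1}]=\sum_{u\ge t}\E[\Delta_ug\,\Delta_uv|\F_{t-1}].
\]
By the Markov property, $v$ depends only on $\F_{t-1}$ and on the variables in $B(t,r+2)$. So \eqref{far} gives $|\Delta_uv|\le k(t,u)$, where
\[
k(t,u)=C\theta(r)\,\theta\big(\min\{(d(t,u)-r-3)_+,W/10\}\big).
\]
This kernel is symmetric, and its row sums are at most $Cr^2\theta(r)$ for large $W$. The Cauchy--Schwarz inequality yields
\[
\E(\Delta_tg)^2\le Cr^2\theta(r)\sum_uk(t,u)\,\E(\Delta_ug)^2 .
\]
Summing over $t$, we obtain
\begin{equation}\label{loc}
\sum_{t:\,d(t,U)>r}\E(\Delta_tg)^2\le\delta_1(r)^2\Var g,\qquad \delta_1(r)=Cr^2\theta(r).
\end{equation}

In (a), every $t$ is farther than $r$ from one of the supports, so \eqref{cov} and \eqref{loc} give the bound with $\delta=2\delta_1$. In (b), take $g=\E[f|Y_U]$, so that $\Var g=\Cov(f,g)$. Splitting the sum \eqref{cov} at distance $r$ from $U$, we find
\[
\Var g\le2\sum_{t:\,d(t,U)\le r}\E(\Delta_tf)^2+2\delta_1(r)^2\Var f+o(1).
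\]
A given $t$ is within distance $r$ of the grid for a fraction at most $Cr/\ell$ of the translates. Taking $r=\lceil\ell^{1/2}\rceil$ proves (b).
\end{proof}

\section{Gluing inequality}\label{glue}

We begin with an inequality for product measures. Let $\Omega_1,\dots,\Omega_n$ be finite sets with strictly positive probability measures $\mu_j$. Suppose that each $\Omega_j$ has a marked element $*$ with $\mu_j(*)\ge\ep$. The {\it join} of $\om^1,\dots,\om^k\in\prod\Omega_j$ is the sequence whose $j$th term is the common value of the $\om^i_j$ if they all agree, and is $*$ otherwise.

\begin{theo}\label{join}
Let $\mu=\prod\mu_j$, and let $A$ be the set of joins of elements of $A_1,\dots,A_k$. Then
\begin{equation}
\mu(A)\ge\prod_{i=1}^k\mu(A_i)^{1+2k/\ep}.
\end{equation}
\end{theo}

\begin{proof}
Write $D(\cdot\|\cdot)$ for relative entropy. First let $p_1,\dots,p_k$ be laws on one factor $\Omega_j$. Couple them so that all $k$ samples equal $a$ with probability $\min_ip_i(a)$. The law $q$ of the join has $q(a)=\min_ip_i(a)$ for $a\ne*$. With $\Phi(u)=u\log u-u+1\ge0$ we have $D(q\|\mu_j)=\sum_a\mu_j(a)\Phi(q(a)/\mu_j(a))$. The terms with $a\neq*$ contribute at most $\sum_iD(p_i\|\mu_j)$. For the last term use $\Phi(u)\le(u-1)^2$ and Pinsker's inequality:
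\[
\frac{(q(*)-\mu_j(*))^2}{\mu_j(*)}\le\frac1\ep\Big(\sum_i\|p_i-\mu_j\|_1\Big)^2\le\frac{2k}\ep\sum_iD(p_i\|\mu_j).
\]
Thus
\begin{equation}\label{one}
D(q\|\mu_j)\le(1+2k/\ep)\sum_iD(p_i\|\mu_j).
\end{equation}

We may assume that no $A_i$ is empty. Sample $\om^i$ from $\nu_i=\mu(\cdot|A_i)$ one coordinate at a time, coupling the $k$ conditional laws as above at each step. Let $\nu$ be the law of the join, and let $q_j$ be the conditional law of its $j$th term given the earlier terms of all the $\om^i$. By the chain rule and convexity, $D(\nu\|\mu)\le\sum_j\E D(q_j\|\mu_j)$. By \eqref{one} and the chain rule for each $\nu_i$,
\[
D(\nu\|\mu)\le(1+2k/\ep)\sum_iD(\nu_i\|\mu)=-(1+2k/\ep)\sum_i\log\mu(A_i).
\]
Since $\nu$ is carried by $A$, the left side is at least $-\log\mu(A)$.
\end{proof}

Two curves, both closed or both open, are {\it $\rho$-close} if they can be parametrized so as to stay within distance $\rho$ of each other. The next theorem is our substitute for the FKG inequality. The events in it need not be monotone.

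\begin{theo}\label{gluing}
For every $k$ and $c>0$ there are $\rho<\infty$ and $c'>0$ with the following property. Let $A_1,\dots,A_k$ be local events of probability at least $c$, and let $\G$ be a family of curves in a bounded region. Suppose that for all configurations $\om^1\in A_1,\dots,\om^k\in A_k$, the union of their plus sets contains a curve of $\G$. Then
\begin{equation}
\PP(\text{some plus curve is $\rho$-close to a curve of }\G)\ge c'.
\end{equation}
\end{theo}

\begin{proof}
Cover the supports and the curves by a simply connected finite union of tiles, and let $U$ be the part of the grid on these tiles. By Theorem \ref{sparse}(b) we can choose $\ell$, depending only on $k$ and $c$, and then a translate of the grid, so that
\[
\sum_i\Var\PP(A_i|Y_U)\le c^2/8.
\]
By Chebyshev's inequality, with probability at least $1/2$ all $k$ conditional probabilities are at least $c/2$. Fix such a value of $Y_U$.

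The interior vertices of a tile form a regular hexagon $H$. The fillings of these hexagons are conditionally independent and uniform, and each has at most $e^{C\ell^2}$ values. Mark the top fillings and apply Theorem \ref{join} with $\ep=e^{-C\ell^2}$. With conditional probability at least $(c/2)^{k(1+2k/\ep)}$, the configuration is a join of some $\om^i\in A_i$.

It remains to find a plus curve in such a join. A curve of $\G$ in the union of the plus sets follows a chain of faces, each of them $+$ in some $\om^i$, with consecutive faces sharing a vertex. Faces outside the hexagons $H$, and faces in hexagons where all fillings agree, keep their colors in the join.

Suppose that the chain enters or leaves a hexagon $H$ which has received the top filling. There it passes between an exterior face $F$ and an interior face $F'$ at a common vertex $v$. Both faces are $+$ in one $\om^i$. The $+$ faces of $\om^i$ at $v$ are consecutive, so one of them is exterior and shares an edge with $H$. By Theorem \ref{hex}(b), in the top filling $F$ is therefore joined, within the tile, to the distinguished $+$ face of $H$. We reroute each such visit through that face. The resulting plus curve is $\rho$-close to the original one, with $\rho=2\ell+2$.
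\end{proof}

\section{Crossing probabilities and the sizes of loops}\label{cross}

In this section coordinates are Euclidean. The vectors $(1,0)$ and $(0,\sqrt3)$ belong to the lattice, and the reflections in both axes preserve $\PP$. We say that some events {\it force} a curve or a connected set if, for every choice of one configuration from each event, the union of the plus sets contains it. Let $\OO(a,b)$ be the event that a closed plus curve in $\{a\le|z|\le b\}$ winds around the origin. A {\it scale} is a sufficiently large power of $4$.

{\it Balanced rectangles.} In a rectangle or a rhombus, either the plus set joins one pair of opposite sides or the minus set joins the other pair. By symmetry, a lattice rhombus of side $n$ has a plus crossing between a given pair of sides with probability at least $1/2$. Crossing between its horizontal sides means crossing vertically a rectangle of width $3n/2$ and height $\sqrt3n/2$. After a rotation by $60^\circ$, the same event gives a horizontal crossing of a rectangle of width $n/2$ and height $\sqrt3n/2$.

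Let $p_{\rm h}(h)$ and $p_{\rm v}(h)$ be the probabilities of horizontal and vertical plus crossings of $[-s,s]\times[-h,h]$. We have just seen that $p_{\rm v}(s/2)\ge1/2$ and $p_{\rm h}(2s)\ge1/2$ for large $s$. Both functions are monotone and upper semicontinuous, and $p_{\rm h}+p_{\rm v}\ge1$. Put
\[
h_s=\min\{h\ge s/2:\ p_{\rm h}(h)\ge1/2\},\qquad \RR_s=[-s,s]\times[-h_s,h_s].
\]
Then $s/2\le h_s\le2s$, and $\RR_s$ is crossed in each direction with probability at least $1/2$.

Let $E_s(I)$ be the event that a plus curve in $\RR_s$ joins the left side to $\{s\}\times I$. By reflection, $\PP(E_s([0,h_s]))\ge1/4$. Let $\al_s$ be the largest $\al\in[0,h_s]$ with $\PP(E_s([\al,h_s]))\ge1/8$. By semicontinuity,
\begin{equation}\label{alpha}
\PP(E_s([0,\al_s]))\ge1/8,\qquad \PP(E_s([\al_s,h_s]))\ge1/8.
\end{equation}
Every horizontal crossing of $\RR_s$ meets every vertical one. This gives two constructions.
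\begin{itemize}
\item The event $E_s(I)$, its mirror image in the vertical axis, and a vertical crossing force a {\it link}: a curve in $\RR_s$ from $\{-s\}\times I$ to $\{s\}\times I$.
\item The event $E_s([\al_s,h_s])$, its three mirror images, and a vertical crossing force a {\it fork}: a connected set in $\RR_s$ which touches each vertical side both at a height $\ge\al_s$ and at a height $\le-\al_s$.
\end{itemize}

{\it Good scales.} A scale $t$ is {\it $c$-good} if, for every $N$, some $8N$ or fewer local events of probability at least $c$ force a lengthwise crossing of $[0,Nt]\times[-12t,12t]$. Take $N=100$, and place six rotated copies of this rectangle along the sides of a regular hexagon of inradius about $30t$. Consecutive crossings meet, so they force a curve around the origin. By Theorem \ref{gluing}, there are $c_*(c)>0$ and $t_0(c)$ such that
\begin{equation}\label{circ}
\PP(\OO(t,100t))\ge c_*(c)\quad\text{if $t\ge t_0(c)$ is $c$-good.}
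\end{equation}

{\it Regular scales are good.} Call $s$ {\it regular} if $\al_s\ge10$ and $\al_{4s}\le8\al_s$. In this case \eqref{alpha} provides an interval $I\subset[0,\al_{4s}]$ of length at most $\al_s$ with $\PP(E_{4s}(I))\ge1/64$. Choose $y\in\sqrt3\,\Z$ nearest to its midpoint, so that $I\subset(y-\al_s,y+\al_s)$. For $j=0,\dots,N-1$, place a link for $I$ in $(6sj,0)+\RR_{4s}$ and a fork in $(6sj+3s,y)+\RR_s$.

The $j$th link lies to the left of the line $x=6sj+4s$. It starts to the left of the rectangle of the $j$th fork, and it ends on that line between the two right prongs of the fork. So it meets the fork. In the same way the next link meets this fork. Hence every regular scale is $(1/64)$-good.

{\it Circuits make $\al_t$ large.} We claim that for each $c>0$ there is $C_1(c)$ such that, for $b\ge a\ge1$,
\begin{equation}\label{grow}
\PP(\OO(a,b))\ge c\quad\Longrightarrow\quad \al_t\ge a\ \text{ for some scale }t\in[b,C_1b].
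\end{equation}
Suppose that $\al_t<a$ for all these scales. For each of them, place links for $[0,\al_t]$ in the rectangles $(2tj,0)+\RR_t$, and copies of $\OO(a,b)$ around the points $((2j+1)t,0)$. Each circuit meets both adjacent links, so $t$ is $\min(c,1/8)$-good.

Apply \eqref{circ} at many large scales with successive ratios $4^4$. By Theorem \ref{sparse}(a), the corresponding events are almost independent. If $C_1$ is large enough, it follows that $\PP(\OO(a,t'/2))\ge15/16$, where $t'$ is the last scale in $[b,C_1b]$. Center this circuit at $(t',0)$. A crossing of $\RR_{t'}$ which ends in $\{t'\}\times[0,a)$ meets the left arc of the circuit, and can follow it to a height at least $a$. Therefore $\PP(E_{t'}([a,h_{t'}]))\ge1/4-1/16$. So $\al_{t'}\ge a$, a contradiction.

{\it Regular scales have bounded ratios.} Let $\al_t\ge10$. Until the first regular scale, $\al$ grows by a factor at least $8$ from each scale to the next, while $\al_s\le2s$ always. Hence
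\begin{equation}\label{next}
\text{there is a regular scale in }[t,\,Ct(t/\al_t)^2].
\end{equation}
Any fixed disc is entirely $+$ with positive probability, so $\PP(\OO(10,b))>0$ for all large $b$. By \eqref{grow} and \eqref{next}, there are arbitrarily large regular scales. If $s$ is one of them, then \eqref{circ} and \eqref{grow}, with $a=s$ and $b=100s$, give a scale $t\in[100s,Cs]$ with $\al_t\ge s$. By \eqref{next}, there is a further regular scale in $[100s,Cs]$. The constant $C$ does not depend on $s$.

We can now state the main result.

\begin{theo}\label{main}
Let $\gamma$ be a curve in the plane, open or closed, and let $\ep>0$. There is $c>0$ such that for all large $n$,
\begin{equation}
\PP(\text{some plus curve is $\ep n$-close to }n\gamma)\ge c.
\end{equation}
In particular, the box-crossing property \eqref{i1} holds for rectangles of every shape and orientation.
\end{theo}

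\begin{proof}
Replace $\gamma$ by an $(\ep/2)$-close polygon whose edges have length at most $\ep/10$ and run in lattice directions, with consecutive edges not parallel. Let $\ep'$ be much smaller than the shortest edge. For large $n$ there is a regular scale $s\in[\ep'n/C,\ep'n]$. A number of events which is bounded in $n$, each of probability at least $1/64$, forces crossings of rectangles of width $24s$ along the slightly prolonged edges of the dilated polygon. Consecutive crossings meet, and Theorem \ref{gluing} applies.

For the lower bound in \eqref{i1}, take for $\gamma$ a segment which passes lengthwise through $\RR$ and extends beyond it. For the upper bound, take a transversal segment and exchange the colors.
\end{proof}

\begin{theo}\label{loops}
The estimates \eqref{i2} and \eqref{i3} hold for all large $n$. Almost surely, the transition graph has no infinite path, and every face is surrounded by infinitely many loops.
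\end{theo}

\begin{proof}
By Theorems \ref{main} and \ref{sparse}(a), with probability bounded below there are a plus circuit near $|z|=1.2n$ and a minus circuit near $|z|=1.8n$. A loop separates them, which proves \eqref{i2}.

There are at least $\ka\log n$ such annuli between the radii $\sqrt n$ and $n/4$, at mutual distances at least $\sqrt n$. By Theorem \ref{sparse}(a), the probability that none contains a loop around the origin is at most $Cn^{-a}$. Distinct components of the transition graph are disjoint, so this gives the upper bound in \eqref{i3}. It also gives both almost sure statements.

Finally, with probability bounded below, a square of side $2n$ has a horizontal plus crossing in its lower third and a horizontal minus crossing in its upper third. A component of the transition graph then runs between them from the left side to the right side. It contains one of the $O(n)$ vertices next to the vertical midline. Translation invariance gives the lower bound in \eqref{i3}.
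\end{proof}

\section{Spin systems without positive association}\label{spinsec}

Consider spins $\sigma_v=\pm1$ on the vertices of the triangular lattice, with a real interaction of finite range. Assume that the interaction is invariant under lattice automorphisms and under $\sigma\to-\sigma$. Call it {\it strongly mixing} if there is a function $\theta$, decaying faster than any power, with the following property. For every finite $\La$ and $v\in\La$, and any two boundary conditions which agree within distance $R$ of $v$, the two conditional probabilities of $\sigma_v=1$ differ by at most $\theta(R)$. Give the hexagonal cell around $v$ the color $\sigma_v$.

\begin{theo}\label{spins}
For every such strongly mixing interaction, the conclusion of Theorem \ref{main} holds.
\end{theo}

\begin{proof}
Revealing the spins of a finite set one at a time shows that the Gibbs measure is unique, and hence symmetric. In Section \ref{grid} take $X_u=Y_u=\sigma_u$, with $+$ spins beyond the two ends of the cylinder. Then \eqref{M} is the hypothesis, conditional probabilities are bounded below, and there is no sign $\sigma_0$. So Theorem \ref{sparse} holds, also when the grid is thickened to the range of the interaction.

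Given the thickened grid, the tiles are independent. Take the filling by $+$ spins as the top filling. Its conditional probability is at least $e^{-C\ell^2}$, and the plus set of a join contains the union of the plus sets. This proves Theorem \ref{gluing}. The proof of Theorem \ref{main} uses only these two theorems, the symmetries, duality, and the positivity of local probabilities.
\end{proof}

For example, the theorem applies to the Ising antiferromagnet throughout Dobrushin's range $6\tanh|\beta|<1$, and at any other temperature at which it is strongly mixing.

\appendix

\section{Proof of Theorem \ref{hex}}\label{AppA}

We construct the matchings from the boundary inwards. A vertex is {\it free} if it has been neither deleted nor matched. Let $F(v)\in\Z/2\Z$ be the indicator of this property.

{\it Removing a side.} Let $v_0,\dots,v_j$ be a side of a hexagon, and let $w_i$ be the interior common neighbor of $v_i$ and $v_{i+1}$. Call the edges $v_iv_{i+1}$ {\it gaps}. Choose one gap $v_kv_{k+1}$, and set $\pi(v_i)=w_i$ for $i\le k$ and $\pi(v_i)=w_{i-1}$ for $i>k$. If $v_k$ and $v_{k+1}$ are both free, match them together. Match every other free $v_i$ with $\pi(v_i)$. What remains is a smaller hexagon whose non-free vertices are all on its boundary, and
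\begin{equation}\label{affine}
F(w)=1+\sum_{\pi(v)=w}F(v).
\end{equation}
Removing the two right sides turns $H_m[a,b]$ into $H_m[a,b-1]$. Removing the top side turns $H_m[a,b]\cap\{y\ge1\}$ into a translate of $H_{m-1}[a-1,b]$. So it suffices to treat regular hexagons.

In a regular hexagon we remove all six sides at once, choosing six pairwise disjoint gaps. Call this a {\it step}. The map $\pi$ sends each ring to the next one, and corners to corners. It maps the unchosen gaps bijectively onto the gaps of the next ring.

{\it Switching a gap.} Let $vv'$ be a gap disjoint from the chosen ones. The rhombus $v,v',\pi(v'),\pi(v)$ has a short diagonal, say $v\pi(v')$. If $v$ is free, we may alter the step: match $v$ with $v'$ if $v'$ is free, and with $\pi(v')$ otherwise. This changes both $F(\pi(v))$ and $F(\pi(v'))$, and it uses exactly one of the edges $vv'$ and $v\pi(v')$. The unaltered step uses neither.

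If $v$ is not free, then $\pi(v)$ is free after the step. So a gap can be switched within two steps, provided that it stays disjoint from the chosen gap and on the same side of it. Disjoint gaps can be switched simultaneously.

{\it Proof of} (a). Never choose the first gap $v_0v_1$ of a side, and in the first two steps choose gaps near the midpoints. The six first gaps then survive and become the six edges of the innermost ring. Any subset of them can be switched during the first two steps. By \eqref{affine}, a switch changes $F$ at the two endpoints of the corresponding edge of the innermost ring. These changes generate all even subsets of that ring. By parity, the number of its free vertices is odd, so we can make it equal to one. Match this vertex with the center.

{\it Proof of} (b). We make the steps in both matchings, with the same chosen gaps. The {\it sign} of a gap is the color of the adjacent face outside the current hexagon. Two adjacent gaps have equal signs exactly when $F$ takes the same value at their common vertex in the two matchings.

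If a gap is neither chosen nor switched, then no dimer separates its exterior face from the two triangles of its rhombus. So it passes its sign to its image, and faces of that color join the two. A switch made in $M_1$ alone reverses the sign of the image.

Call a gap {\it safe} if it is negative, or if it is adjacent to a positive gap. Of two adjacent gaps at least one is safe. We choose only safe gaps, and we switch only negative ones. After each step, every originally positive gap is then still joined by a plus curve to a positive gap of the current ring.

In the first four steps, choose on each side a safe gap from two adjacent gaps at its middle. The gaps at distance more than $10$ from the midpoints form six arcs. Divide them into two classes, alternately along each arc. Switch the negative gaps of the first class in steps 1 and 2, and those of the second class in steps 3 and 4. A bounded number of negative gaps remain, all near the midpoints. Choose them one at a time in the following steps, taking a middle gap on any side which has none left.

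After a bounded number of steps all gaps are positive, so the two matchings have the same free vertices. By (a), we can complete both with the same dimers. The remaining hexagon is then entirely $+$, which proves (b).

\section{Proof of Theorem \ref{half}}\label{AppB}

A lattice automorphism changes $K$ only by an overall sign and conjugation with a diagonal matrix of signs. Replacing $R$ by $-R^{\rm T}$ interchanges left and right in \eqref{Rb}. It is therefore enough to treat $\mathbb H=\{y\ge0\}$.

{\it The symbol.} On functions $z^x\psi_y$, the matrix \eqref{K} acts by
\[
(\KK(z)\psi)_y=(-1)^y(z-z^{-1})\psi_y+(1+(-1)^yz^{-1})\psi_{y+1}-(1-(-1)^yz)\psi_{y-1}.
\]
We have $\KK(z)^{\rm T}=-\KK(z^{-1})$. Put $z=e^{ik}$, $s=\sin k$, $c=\cos k$. Then $i\KK$ is Hermitian, and its diagonal part anticommutes with its off-diagonal part. The off-diagonal entries have the alternating moduli $2|\cos(k/2)|$ and $2|\sin(k/2)|$. Hence, on the whole line,
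\[
(i\KK)^2\ge4s^2+4-4|s|\ge3.
\]
So $K$ is invertible on $\ell^2(\Z^2)$. The exponential decay of $K^{-1}$ follows from the analyticity of its symbol.

Now restrict $\KK(z)$ to $y\ge0$. For $|z|=1$ it is Fredholm of index zero. Let $z\ne\pm1$, and let $\psi$ lie in its kernel. The square-summable solutions of the recurrence form a line, which is invariant under the shift by two. As $\psi_{-1}=0$, we get $\psi_1=0$. The equation at $y=0$ then gives $\psi_0=0$, and so $\psi=0$. At $z=1$ the operator splits into invertible $2\times2$ blocks. At $z=-1$ it does so after the row $y=0$ is removed.

Let $\mathfrak m(z)=\KK(z)^{-1}_{00}$. The Schur complement formula gives
\begin{equation}\label{schur}
\mathfrak m(z)^{-1}=z-z^{-1}+(2+z+z^{-1})\,\mathfrak m(-z).
\end{equation}
Thus $\KK(z)^{-1}$ is analytic near the unit circle, except for a simple pole at $z=-1$. The residue is $1/2$ in the $(0,0)$ entry. It is zero in the other entries, because the couplings between rows $0$ and $1$ vanish at $z=-1$.

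{\it Monotonicity.} Write $\mathfrak m(e^{ik})=-ig(k)$. The function $g$ is real and odd. Using \eqref{schur} at $z$ and at $-z$, we obtain
\[
2s(1-c)g^2+2(s^2+c)g-s=0.
\]
For $0<k<\pi$ the two roots have opposite signs, and $g\sim1/(2s)$ as $k\to\pi$. Therefore, with $D=1+s^2+s^4$,
\begin{equation}
g=\frac{s}{s^2+c+\sqrt D}\,,\qquad
g'=\frac{1+c\big((1-s^4)D^{-1/2}-s^2\big)}{(s^2+c+\sqrt D)^2}\,.
\end{equation}
The quantity multiplying $c$ lies in $[-1,1]$, and it equals $1$ at $k=0$. Hence $g'>0$ on $(-\pi,\pi)$. Near $\pi$, the function $g$ is $-1/(2(k-\pi))$ plus a real-analytic function. It follows that, for a small fixed $\eta>0$,
\begin{equation}\label{accr}
\operatorname{Re}\mathfrak m(e^{-\eta+ik})=\operatorname{Im}g(k+i\eta)\ge\ka\qquad\text{for all real }k.
\end{equation}

{\it The flat boundary.} Define
\[
R_0(p,q)=\frac1{2\pi i}\oint_{|z|=e^{-\eta}}z^{p_1-q_1}\,\KK(z)^{-1}_{p_2q_2}\,\frac{dz}z\,.
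\]
Then $KR_0=R_0K=I$ in $\mathbb H$. The matrix $-R_0^{\rm T}$ is given by the same integral over $|z|=e^\eta$. Taking the residue at $-1$, we get
\[
R_0+R_0^{\rm T}=\chi\chi^{\rm T},\qquad \chi(x,y)=2^{-1/2}(-1)^x\mathbf 1_{\{y=0\}}.
\]
The weighted kernel $e^{\eta(p_1-q_1)}R_0(p,q)$ has the symbol $\KK(e^{-\eta+ik})^{-1}$. This is the uniformly bounded inverse of a tridiagonal matrix, so its entries are $O(e^{-\ka|p_2-q_2|})$. By \eqref{accr}, the weighted kernel restricted to row $0$ has real part at least $\ka$. Hence {\it every} principal submatrix of this restriction has an inverse of norm at most $1/\ka$.

{\it Removing $S$.} Put $B=((R_0)_{SS})^{-1}$ and $R=R_0-(R_0)_{\cdot S}B(R_0)_{S\cdot}$. This kernel vanishes when either argument is in $S$, and it inverts $K$ on $\mathbb H\setminus S$ from both sides. The weighted bounds give, uniformly in $S$,
\begin{equation}\label{wb}
|R(p,q)-R_0(p,q)|\le Ce^{-\eta(p_1-q_1)}e^{-\ka(p_2+q_2)}.
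\end{equation}
So $R(p,q)=O(e^{-\ka|p-q|})$ whenever $q_1\le p_1$.

Let $P\phi=\phi-(R_0)_{\cdot S}B\phi_S$. Then $R=PR_0=PR_0P^{\rm T}$, and hence
\[
R+R^{\rm T}=\be\be^{\rm T},\qquad \be=P\chi.
\]
This proves \eqref{Rb} with $\varsigma=1$. Since $\be(p)^2=2R(p,p)$ and $\chi(p)^2=2R_0(p,p)$, the bound \eqref{wb} gives the decay of $\be$. Finally, $(K\be)\be^{\rm T}=KR+KR^{\rm T}=0$, so $K\be=0$.

\section{Proof of Theorem \ref{mix}}\label{AppC}

Functions on $\La$ are extended by zero. A {\it source} is a vertex $s\in\La$ within distance $3$ of the origin. If $\La$ is stepped, we require that $s$ be the origin or one of its neighbors. We write $\psi=G_\La(\cdot,s)$, so that $K\psi=\delta_s$ on $\La$. The main task is to bound $\psi$ uniformly in $m$.

{\it Filling two holes.} For fixed $D$ and large $m$,
\begin{equation}\label{holes}
Z(\La-p-q)\le C_DZ(\La)\qquad\text{if }|p|,|q|\le D.
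\end{equation}
To see this, take a matching of $\La-p-q$. In a stepped strip, first lift each hole $(x,0)$ out of row $0$ as follows. Let $u=(x,1)$. If $u$ is the other hole, match the two holes and stop. If $u$ is matched with $(x+1,0)$, match $(x,0)$ with $(x+1,0)$, which moves the hole to $u$. Otherwise match $(x,0)$ with $u$, which moves the hole to the former partner of $u$.

Both holes now lie in a hexagon of bounded size whose interior vertices belong to $\La$. Keep the dimers with an endpoint outside it, and rematch its other vertices by Theorem \ref{hex}(a). This map is boundedly many-to-one, which proves \eqref{holes}.

We can already prove the lower bound in (b). Let $z$ and $z_0$ be distinct neighbors of the origin in $\La$. Then
\[
Z(\La-0-z_0)\le\sum_{z'\sim z}Z\big((\La-0-z)-z_0-z'\big)\le CZ(\La-0-z),
\]
by \eqref{holes} with the step moved one unit to the right. Summing over $z_0$ gives $Z(\La)\le CZ(\La-0-z)$.

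{\it Solutions near a straight boundary.} For a set $E$ of oriented edges define the flux
\[
J_E(\phi,\psi)=\sum_{(q,q')\in E}K(q,q')\big(\phi(q)\psi(q')+\psi(q)\phi(q')\big).
\]
If $\partial Q$ is the set of edges leaving a finite set $Q$, antisymmetry gives Green's formula,
\begin{equation}\label{green}
\sum_{q\in Q}(\phi\,K\psi+\psi\,K\phi)(q)=J_{\partial Q}(\phi,\psi).
\end{equation}

Let $Q$ be a coordinate rectangle of width $w$ and height $h$ standing on the boundary row of $\mathbb H\setminus S$. Suppose that $K\psi=0$ in $Q\setminus S$, and that $|\psi|\le N$ in and next to $Q$. Let $J_x$ be the flux from column $x$ to column $x+1$ within the height of $Q$. By \eqref{green} with $\phi=\be$, the quantity $J_x(\be,\psi)$ is independent of $x$ up to $O(Nwe^{-\ka h})$. By \eqref{green} with $\phi=R(p,\cdot)$ and \eqref{Rb}, for $p\in Q\setminus S$ we have
\begin{equation}\label{chan}
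\begin{gathered}
\psi(p)=c\,\be(p)+O\Big(\sum_qe^{-\ka|p-q|}|\psi(q)|\Big)+O(Nwe^{-\ka h}),\\
c=-\varsigma J_x(\be,\psi)+O(Nwe^{-\ka h}).
\end{gathered}
\end{equation}
Here $q$ runs over the vertices next to the three free sides of $Q$, and $x$ is any column from one vertical side to the other.

{\it A maximum principle.} Let $N(I)$ be the maximum of $|\psi(p)|$ over $p_1\in I$. Let $I\supset[-2m,2m]$ be an interval whose $m$-neighborhood $I^+$ lies in $[a+2m,b-2m]$. We claim that for large $m$,
\begin{equation}\label{max}
N(I)\le C+\tfrac12N(I^+).
\end{equation}
Write $N=N(I^+)$, and call a quantity {\it negligible} if it is $O(Ne^{-\ka m})$. Since $b-a\le m^5$, the errors $Nwe^{-\ka h}$ below are negligible. Let $p_1\in I$.

First suppose that $p$ is at distance at least $D_1$ from the top and bottom rows. Apply \eqref{green} with $\phi=K^{-1}(p,\cdot)$ in a box of size $D_1/2$ around $p$. This gives $|\psi(p)|\le C+CD_1e^{-\ka D_1}N$. Fix $D_1$ so that the last term is at most $N/2$.

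Next consider the bottom. Apply \eqref{chan} to the two rectangles of height $3m/2$ which stand on the bottom row and extend from $x=\pm5$ to just inside the ends of $I^+$. Call the coefficients $c_\pm$, and evaluate them on the sides $x=\pm5$. There $|\psi|\le C_D$ up to height $D$, by \eqref{ratio} and \eqref{holes}, and $|\psi|\le N$ higher up. Therefore
\begin{equation}\label{cb}
|c_\pm|\le C_D+Ce^{-\ka D}N+\text{negligible}.
\end{equation}
By \eqref{chan}, the same bound, with constants depending on $D_1$, holds for $\psi(p)$ within distance $D_1$ of the bottom when $|p_1|\ge5$. When $|p_1|<5$, it follows from \eqref{holes}.

Finally consider the top. Apply \eqref{chan} to the rectangle hanging from the top row down to $y=m/2$, over $I^+$ without its end columns. Call the coefficient $c_{\rm t}$. There is no source to the right of column $m$. So by \eqref{green}, the total flux $J(\psi,\psi)$ from column $m$ to column $m+1$ is zero.

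On the lower half of this cut, $\psi=c_+\be$ up to negligible terms. Its contribution to the flux is $O(c_+^2)+O(N^2e^{-\ka m})$. On the upper half, $\psi=c_{\rm t}\be_{\rm t}$ up to negligible terms, where $\be_{\rm t}$ belongs to the upper boundary. By the second line of \eqref{chan}, its contribution is
\[
c_{\rm t}J_m(\be_{\rm t},\psi)+O(N^2e^{-\ka m})=\pm c_{\rm t}^2+O(N^2e^{-\ka m}).
\]
Thus $|c_{\rm t}|\le C|c_+|+\text{negligible}$, and the bound \eqref{cb} also holds for $\psi(p)$ near the top. Choosing $D$ large, and then $m$ large, proves \eqref{max}.

{\it A rough bound.} Let $b-a\le2m^4$. Let $s$ be a source, or any vertex if $\La$ is flat. We claim that for every $p\in\La$,
\begin{equation}\label{rough}
Z(\La-s-p)\le e^{Cm^2}Z(\La).
\end{equation}
A {\it window} will mean a hexagon of one of the two forms in Theorem \ref{hex}(a), of length $O(m)$, whose interior vertices belong to $\La$. If $|p_1-s_1|\le10m$, the proof of \eqref{holes} applies with one window. In a stepped strip with $p\notin H_m[0,b]$, we first lift $s$ out of row $0$.

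Otherwise choose windows $V\ni s$ and $V'\ni p$ which span the full height of the strip. In a stepped strip take $V=H_m[0,m]$. Let $B$ be the part of $\La$ between the windows, and $A$ the rest of $\La\setminus(V\cup V')$. A {\it cover} of $B$ is a matching in $\La$ which covers $B$ and all of whose dimers meet $B$. Covers of $A$ are defined in the same way, and we denote their number by $n_A$.

A cover of $B$ has {\it type} $0$ if the number of its dimers entering $V$ has the parity that occurs in perfect matchings of $\La$. Otherwise it has type $1$. Let $z_0,z_1$ be the numbers of covers of the two types. By Theorem \ref{hex}(a), a cover of $A$ and a type $0$ cover of $B$ always extend to a perfect matching. A perfect matching of $\La-s-p$ induces a cover of type $1$. Hence
\[
Z(\La)\ge n_Az_0,\qquad Z(\La-s-p)\le e^{Cm^2}n_Az_1.
\]
It remains to show that $z_1\le e^{Cm^2}z_0$. We may assume that $z_1>0$.

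Build a flat strip $\La^*$ from five consecutive parts $V_1,B,V_2,B',V_3$, in the direction from $s$ to $p$. Here $B'$ is a translate of $B$, and the $V_i$ are windows of full height and length $25m$. The vertices of the $V_i$ adjacent to $B$ and $B'$ are present or deleted exactly as in $\La$. By deleting at most one more vertex from the top side of each $V_i$, we arrange that $|\La^*|$ is even and that its perfect matchings have type $0$ on $B$ and type $1$ on $B'$. Then
\[
z_0z_1\le Z(\La^*)\le e^{Cm^2}z_0z_1.
\]

Let $s^*$ and $p^*$ be the middle vertices of the bottom sides of $V_1$ and $V_2$. Translate so that $s^*$ is a source, and let $\psi^*=G_{\La^*}(\cdot,s^*)$. If $q\in V_1\cup V_3$, a perfect matching of $\La^*-s^*-q$ has opposite types on $B$ and $B'$. So $|\psi^*(q)|\le e^{Cm^2}$ by \eqref{ratio}. Now \eqref{max}, with $I$ as large as possible, gives $|\psi^*|\le e^{Cm^2}$ on all of $\La^*$.

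On the other hand, any two covers of type $1$, on $B$ and on $B'$, extend to a perfect matching of $\La^*-s^*-p^*$. Equality holds in \eqref{ratio} for this pair of vertices. Therefore
\[
e^{Cm^2}\ge|\psi^*(p^*)|\ge e^{-Cm^2}z_1^2/(z_0z_1),
\]
which proves \eqref{rough}.

{\it The uniform bound.} Let $b-a=2L$, and let the source be at distance at least $3L/4$ from both ends. Iterate \eqref{max} about $m^3/4$ times, and then use \eqref{ratio} and \eqref{rough}. Since $2^{-m^3/4}e^{Cm^2}\to0$, we obtain
\begin{equation}\label{unif}
N([-L/4,L/4])\le C.
\end{equation}

{\it Proof of} (a). Formula \eqref{green} with $Q=\La$ gives
\[
K^{-1}(p,q)-G_\La(p,q)=\sum_{u\in\La,\ u'\notin\La}K(u,u')\,G_\La(u,q)\,K^{-1}(p,u').
\]
If $|u_1|\le L/8$, then $u$ is next to the top or bottom row. After a translation, and a rotation by $\pi$ if necessary, it is a source. So $|G_\La(u,q)|=|G_\La(q,u)|\le C$ by \eqref{unif}, while $|K^{-1}(p,u')|\le Ce^{-\ka m}$. For the other $u$ use \eqref{rough} and $|K^{-1}(p,u')|\le Ce^{-\ka L}$. This proves (a).

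{\it Proof of} (b). Consider the four functions
\[
G_\La(\cdot,0),\qquad G_{\La'}(\cdot,0),\qquad G_\La(\cdot,z),\qquad G_{\La'}(\cdot,z),
\]
and the set $Q=\La\cap([-m,m]\times[0,m])$. Put $\Delta=G_{\La'}(0,z)-G_\La(0,z)$. By \eqref{green} and antisymmetry, the matrix of their mutual fluxes through $\partial Q$ is exactly
\begin{equation}\label{gram}
\begin{pmatrix}0&0&0&\Delta\\0&0&-\Delta&0\\0&-\Delta&0&0\\\Delta&0&0&0\end{pmatrix}.
\end{equation}

By \eqref{unif}, the four functions are bounded in the middle part of the strips. On the top side of $Q$ they are $O(e^{-\ka m})$, by \eqref{green} with $K^{-1}$ in a box of size $m/2$. On the right side of $Q$ they are, by \eqref{chan}, multiples of a single vector $\be$ up to $O(e^{-\ka m})$. The vector is the same for both strips, because their bottom rows agree there. The same is true on the left side.

Hence \eqref{gram} is within $Ce^{-\ka m}$ of a matrix of rank at most two. All four of its singular values equal $|\Delta|$, so $|\Delta|\le Ce^{-\ka m}$. The two probabilities in (b) are $|G_\La(0,z)|$ and $|G_{\La'}(0,z)|$, and the proof is complete.

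\end{document}
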